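# Total variation mixing implies uniform mixing via sub-Gaussian shifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** Saloff-Coste asked whether the $L^1$ and $L^2$ mixing times of Brownian motion on a compact group agree up to a factor independent of the dimension $n$. Even for flat tori, the best bound we know of is $O(\log^2 n)$, which relies on the reverse Minkowski theorem.

We settle the question. On every compact manifold with nonnegative Ricci curvature, the uniform mixing time is at most $9$ times the $L^1$ mixing time. This covers flat tori and all bi-invariant metrics. For left-invariant metrics the answer is negative: the ratio can be as large as $c\sqrt n/\log n$.

The positive result adapts the sub-Gaussian shifts that Altschuler and Chewi introduced to compute warm starts. Optimizing the shift gives a sharp inequality that exchanges running time for Rényi order. As a further application, the Langevin diffusion for a smooth log-concave measure, started from a typical point, mixes in Rényi divergence within $O(\log n)$ relaxation times.

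## 1 Introduction

Let $(P_t)$ be the heat semigroup of a compact $n$-dimensional Riemannian manifold, and let $k_t$ be its kernel with respect to the normalized volume $\mathfrak m$. Each $r\in[1,\infty]$ gives a distance to equilibrium and a mixing time:
$$D_r(t):=\sup_x\|k_t(x,\cdot)-1\|_{L^r(\mathfrak m)},\qquad T_r(\varepsilon):=\inf\{t:D_r(t)\le\varepsilon\},\qquad T_r:=T_r(1/4).$$
Clearly $T_1\le T_2\le T_\infty$. This paper concerns the converse, which Saloff-Coste [SC10] raised for compact groups (see also [DR16]):

> *Is $T_2\le C\,T_1$ for a constant $C$ that does not depend on the dimension?*

**The gap between $r=1$ and $r>1$.** By interpolation, the times $T_r$ with $r>1$ are comparable to one another [CS08]. This argument gives nothing at $r=1$. Total variation ignores rare events, whereas the $L^2$ distance may be dominated by a rare event on which the density is exponentially large in $n$.

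**Flat tori.** On $\mathbb R^n/\Lambda$, the quantity $\sqrt{4\pi T_\infty(\varepsilon)}$ is the smoothing parameter of the lattice $\Lambda$ [MR07]. It is the standard sufficient condition for a Gaussian to be statistically close to uniform modulo $\Lambda$. Here the question asks whether this condition is also necessary, up to a constant. Dadush and Regev [DR16] reduced an approximate answer to a reverse Minkowski inequality, which Regev and Stephens-Davidowitz [RS24] then proved. This gives $T_\infty=O(\log^2 n)\,T_1$.

### 1.1 Contributions

Below, $\mathcal R_q$ is the Rényi divergence of order $q$. *Nonnegative curvature* means $\mathrm{Ric}+\nabla^2V\succeq0$, where $\mathfrak m\propto e^{-V}$; see §2.

**Result 1: Exchanging time for Rényi order.**

**Theorem 1.1.** *Under nonnegative curvature, for every point $x$ and all $t>0$, $q>1$ and $0<p<q$,*
$$\mathcal R_q(\delta_xP_{qt}\,\|\,\mathfrak m)\le\mathcal R_p(\delta_xP_{pt}\,\|\,\mathfrak m).$$

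Orders $p<1$ are controlled by total variation, and orders $q>1$ control $L^q$ norms. The inequality therefore crosses the gap described above.

**Result 2: The answer to Saloff-Coste's question.**

**Theorem 1.2** (summary of Theorems 4.1 and 4.2). *Under nonnegative curvature, $T_2\le5T_1$ and $T_\infty\le9T_1$. In contrast, $SO(3)^N$ has a left-invariant metric with $T_1=O(\log N)$ and $T_2=\Omega(\sqrt N)$.*

| Setting | $T_\infty/T_1$ | Reference |
|---|---|---|
| Compact simple Lie groups, bi-invariant metric | $O(1)$ | [SC94, SC04] |
| Flat tori | $O(\log^2n)$ | [DR16, RS24] |
| **All nonnegatively curved compact manifolds** | $\le 9$ | **Theorem 4.1** |
| **Some left-invariant metrics** | $\Omega(\sqrt n/\log n)$ | **Theorem 4.2** |

When mixing takes many relaxation times, the constants $5$ and $9$ improve to $2+o(1)$ and $4+o(1)$. These are optimal in the weighted setting.

We also answer the infinite-dimensional form of the question, which comes from the program of Bendikov and Saloff-Coste [BS01, SC10]. If a central Brownian semigroup on a compact group is absolutely continuous at all times, then it has continuous densities. Without centrality this can fail (Corollary 4.4).

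**Result 3: Warm starts from typical points.**

**Theorem 1.3** (informal version of Theorem 5.1). *Let $\mathfrak m$ be a smooth log-concave measure on $\mathbb R^n$ with spectral gap $\lambda$. From most starting points, the Langevin diffusion reaches $\mathcal R_q\le1$ in time $O(q\lambda^{-1}\log n)$.*

The usual spectral gap argument gives a time of order $n/\lambda$. Logarithmic dependence on $n$ is normally derived from a log-Sobolev inequality, which $\mathfrak m$ need not satisfy.

### 1.2 Challenges and techniques

**Sub-Gaussian shifts.** Altschuler and Chewi [AC24] bound a Rényi divergence in two steps. They first move the law of the process to a well-behaved surrogate by a random shift. They then pay for the shift with fresh noise. Their key observation is that the shift should be measured in the sub-Gaussian Orlicz norm: bounded shifts are unavailable, and moment bounds are too weak.

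**Obtaining the shift from total variation.** In [AC24] the shift comes from a contractive coupling, and on a flat torus synchronous coupling does not contract at all. We obtain the shift from concentration of measure. If $\mu=\delta_xP_t$ is close to $\mathfrak m$ in total variation, then every set of large $\mathfrak m$-measure has $\mu$-measure at least $1/2$. Since $\mu$ has Gaussian concentration at scale $\sqrt t$, all of its mass can be moved into that set by a shift of Orlicz norm $O(\sqrt t)$. A further time $O(t)$ pays for this shift. Neither step involves the dimension.

**The sharp form.** We let the surrogate depend on the test function. The best shift is then an infimal convolution, and an inequality of Bobkov, Gentil and Ledoux [BGL01] evaluates its cost.

**The counterexample.** We drive $N$ rotations by one shared noise and $N$ private noises. Typically they all mix in time $O(\log N)$. If the shared noise stays small, which has a probability independent of $N$, none of them mixes.

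### 1.3 Related work

**Shifted divergences and Harnack inequalities.** Shifted Rényi divergences originate in differential privacy [FMTT18]. The cost of a deterministic shift is given by Wang's Harnack inequality [Wan97]; see [AC23] for this correspondence. Wang combined his inequality with Gaussian integrability of the stationary measure. We use concentration of the law at time $t$.

**Cutoff.** Salez [Sal25] used the local Poincaré inequality to compare entropy and total variation mixing under nonnegative curvature; see also [PS25, Ped26]. His varentropy inequality is the infinitesimal case $p,q\to1$ of Theorem 1.1, and it is the closest precedent we know. Entropy bounds alone do not control $L^q$ norms.

**Hypercontractivity.** Kook and Vempala [KV25] raise the Rényi order along the heat flow when the *second* argument of the divergence satisfies a log-Sobolev inequality. Theorem 3.1 assumes it for the *first* argument. Formally, it is a reverse counterpart of their result in the sense of Borell [Bor82].

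**Lamplighters.** The mechanism of our counterexample is modelled on lamplighter walks, whose total variation and uniform mixing times differ [PR04].

**Typical starting points.** Liang, Mitra and Wibisono [LMW24] study the mutual information between the endpoints of a Langevin trajectory. They obtain exponential decay under strong log-concavity and polynomial decay under log-concavity. The log-Sobolev constant of an isotropic log-concave measure can be as large as the diameter of its support [LV24].

### 1.4 Organization

Section 2 collects background. Section 3 develops the shift argument and proves Theorem 1.1. Section 4 compares mixing times, and §5 treats typical starting points. Open questions are in §6, and two deferred proofs are in the appendices.

## 2 Preliminaries

### 2.1 Notation and setting

Throughout, $M$ is a complete connected Riemannian manifold with distance $d$. It either has no boundary, or is compact with convex boundary. The probability measure $\mathfrak m\propto e^{-V}\mathrm{vol}$ has a smooth potential $V$. We set $L=\Delta-\nabla V\cdot\nabla$, with Neumann boundary conditions, and $P_t=e^{tL}$. The spectral gap of $-L$ is $\lambda$. The letters $c,C$ denote positive universal constants.

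A *test function* is a measurable function that is bounded above and bounded away from zero. For such $F$ and real $r\ne0$, put $\|F\|_{L^r(\mu)}=(\int F^r\,d\mu)^{1/r}$. For $r=0$, put $\|F\|_{L^0(\mu)}=\exp\int\log F\,d\mu$. The sub-Gaussian Orlicz norm is $\|\xi\|_{\psi_2}=\inf\{w>0:\mathbb Ee^{\xi^2/w^2}\le2\}$.

A probability measure $\mu$ on $M$ satisfies $\mathrm{LSI}(\sigma^2)$ if it is absolutely continuous and $\mathrm{Ent}_\mu(f^2)\le2\sigma^2\int|\nabla f|^2d\mu$ for all bounded Lipschitz $f$. Theorem 1.1 uses curvature only through the following two classical facts.

**Lemma 2.1** ([BGL14, §§5.5–5.6], [Wan97]; with boundary, [Wan14, Ch. 3]). *Suppose $\mathrm{Ric}+\nabla^2V\succeq0$. For all $x,y$ and $t>0$:*

1. *$\delta_xP_t$ satisfies $\mathrm{LSI}(2t)$.*
2. *$\mathcal R_q(\delta_xP_t\|\delta_yP_t)\le q\,d(x,y)^2/(4t)$ for all $q\ge1$.*

By (2.2) below, the second statement is equivalent to Wang's inequality $(P_tf(x))^a\le P_tf^a(y)\exp\frac{a\,d(x,y)^2}{4(a-1)t}$ for $a>1$.

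### 2.2 Rényi divergences

Let $\mu,\nu$ have densities $u,v$ with respect to a common measure. For $p>0$ with $p\ne1$, set
$$\mathcal R_p(\mu\|\nu)=\frac1{p-1}\log\int u^pv^{1-p},$$
and set $\mathcal R_1=\mathsf{KL}$. This quantity is nondecreasing in $p$. For $p<1$ we have $u^pv^{1-p}\ge\min(u,v)$, so
$$\mathcal R_p(\mu\|\nu)\le\frac1{1-p}\log\frac1{1-\mathsf{TV}(\mu,\nu)}.\tag{2.1}$$
For $q>1$ and $a=q/(q-1)$, the duality between $L^q$ and $L^a$ gives
$$e^{\mathcal R_q(\mu\|\nu)}=\sup_{f\text{ test}}\frac{(\int f\,d\mu)^a}{\int f^a\,d\nu}.\tag{2.2}$$

**Lemma 2.2** (change of measure). *For $p>0$, $\beta=1-1/p$ and any test function $F$,*
$$\|F\|_{L^\beta(\mu)}\le e^{\mathcal R_p(\mu\|\nu)}\int F\,d\nu.$$

*Proof.* For $p>1$, apply (2.2) to $f=F^\beta$. For $p=1$, this is the Donsker–Varadhan inequality. For $p<1$, Hölder's inequality gives
$$e^{(p-1)\mathcal R_p(\mu\|\nu)}=\int(F^\beta u)^p(Fv)^{1-p}\le\|F\|_{L^\beta(\mu)}^{p-1}\Big(\int F\,d\nu\Big)^{1-p}.$$
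Raise both sides to the negative power $1/(p-1)$. ∎

## 3 Lowering the Rényi order by a shift

Fix $q>1$. Call a Markov kernel $P$ on $M$ *$\rho$-regularizing* if
$$\mathcal R_q(\delta_xP\|\delta_yP)\le\frac{q\,d(x,y)^2}{2\rho^2}\qquad\text{for all }x,y.$$

**Theorem 3.1** (order reduction). *Let $\mu$ satisfy $\mathrm{LSI}(\sigma^2)$ and let $P$ be $\rho$-regularizing. For every probability measure $\nu$,*
$$\mathcal R_q(\mu P\|\nu P)\le\mathcal R_p(\mu\|\nu),\qquad p=\frac{q\sigma^2}{\sigma^2+\rho^2}.$$

Equality holds when $\mu$ and $\nu$ are Gaussians with covariance $\sigma^2I$ and $P$ adds $\mathcal N(0,\rho^2I)$ noise.

In §3.1 we give a direct argument with Orlicz shifts, which already yields a dimension-free comparison of mixing times. In §3.2 we optimize the shift and prove the theorem. Throughout, set
$$a=\frac q{q-1},\qquad\tau=\frac{\rho^2}{q-1}.$$

### 3.1 Shifting onto a good set

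**Lemma 3.2** (cost of a shift). *Let $P$ be $\rho$-regularizing, let $f$ be a test function, and let $F=P(f^a)$. For all $x,y$,*
$$Pf(x)\le F(y)^{1/a}\exp\frac{d(x,y)^2}{2\tau}.$$

*Proof.* Apply (2.2) to $\delta_xP$ and $\delta_yP$, and use $q/a=q-1$. ∎

The next statement is our analogue of the shift-reduction lemma of [AC24].

**Proposition 3.3.** *Let $P$ be $\rho$-regularizing and let $X\sim\mu$. Suppose that $\|d(X,A)\|_{\psi_2}\le w$ for every Borel set $A$ with $\mu(A)\ge1/2$, where $w^2\le2\tau$. If $\mathsf{TV}(\mu,\nu)\le1/4$, then*
$$\mathcal R_q(\mu P\|\nu P)\le\log4+\frac{qw^2}{2\rho^2}\log2.$$

*Proof.* Take a test function $f$ with $\int F\,d\nu=\int f^a\,d(\nu P)=1$, and let $A=\{F\le4\}$. Markov's inequality gives $\nu(A)\ge3/4$, so $\mu(A)\ge1/2$. Shift $X$ into $A$ by taking the infimum over $y\in A$ in Lemma 3.2. This gives
$$\int f\,d(\mu P)\le4^{1/a}\,\mathbb E\exp\frac{d(X,A)^2}{2\tau}\le4^{1/a}\,2^{w^2/(2\tau)}.$$
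The last step is Jensen's inequality, which applies because $w^2\le2\tau$. Now use (2.2). ∎

To construct shifts, we use the infimal convolution
$$Q_sg(x)=\inf_y\Big\{g(y)+\frac{d(x,y)^2}{2s}\Big\}.$$

**Lemma 3.4** ([BGL01]). *If $\mu$ satisfies $\mathrm{LSI}(\sigma^2)$, then for every bounded measurable $g$, every $b\in\mathbb R$ and every $s>0$,*
$$\|e^{Q_sg}\|_{L^{b+s/\sigma^2}(\mu)}\le\|e^g\|_{L^b(\mu)}.$$

Appendix A gives the short proof in our setting.

Take $b=-1$, $s=2\sigma^2$ and $g=K\mathbf 1_{A^c}$, and let $K\to\infty$. We obtain Maurey's inequality [Mau91],
$$\mathbb E\exp\frac{d(X,A)^2}{4\sigma^2}\le\frac1{\mu(A)}.$$
So the concentration hypothesis of Proposition 3.3 holds with $w=2\sigma$.

Now assume nonnegative curvature and take $q=2$, $\mu=\delta_xP_t$ and $P=P_{2t}$. Then $w^2=8t=2\tau$, and we conclude that
$$\mathsf{TV}(\delta_xP_t,\mathfrak m)\le\tfrac14\quad\Longrightarrow\quad\|k_{3t}(x,\cdot)\|_{L^2(\mathfrak m)}\le4.$$

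### 3.2 Proofs of Theorems 3.1 and 1.1

*Proof of Theorem 3.1.* Let $f$ be a test function, $F=P(f^a)$ and $g=a^{-1}\log F$. Choosing the best $y$ in Lemma 3.2 gives $Pf\le e^{Q_\tau g}$. Let $b=1-\tau/\sigma^2$, so that
$$\frac ba=\frac{q-1}q-\frac{\rho^2}{q\sigma^2}=1-\frac1p.$$
By Lemma 3.4 and then Lemma 2.2,
$$\Big(\int f\,d(\mu P)\Big)^a\le\|e^{Q_\tau g}\|_{L^1(\mu)}^a\le\|e^g\|_{L^b(\mu)}^a=\|F\|_{L^{1-1/p}(\mu)}\le e^{\mathcal R_p(\mu\|\nu)}\int f^a\,d(\nu P).$$
The claim follows from (2.2). ∎

*Proof of Theorem 1.1.* Apply Theorem 3.1 with $\mu=\delta_xP_{pt}$, $\nu=\mathfrak m$ and $P=P_{(q-p)t}$. By Lemma 2.1 we may take $\sigma^2=2pt$ and $\rho^2=2(q-p)t$. Then $q\sigma^2/(\sigma^2+\rho^2)=p$. ∎

## 4 Comparing mixing times

**Theorem 4.1** (nonnegative curvature). *Let $M$ be compact with $\mathrm{Ric}+\nabla^2V\succeq0$. For every $\varepsilon\in(0,1/2]$,*
$$T_2(\varepsilon)\le5\,T_1(\varepsilon),\qquad T_\infty(\varepsilon)\le9\,T_1(\varepsilon).$$
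*Moreover,*
$$T_2\le2T_1+5\sqrt{T_1/\lambda},\qquad T_\infty\le4T_1+10\sqrt{T_1/\lambda}.$$
*In this class, the leading constants $2$ and $4$ cannot be lowered.*

Bi-invariant metrics on compact Lie groups have nonnegative Ricci curvature, so the theorem applies to all of them. Left invariance alone is not enough.

**Theorem 4.2** (left-invariant metrics). *For all large $N$, there is a left-invariant Riemannian metric on $SO(3)^N$ whose Brownian motion satisfies $T_1\le C\log N$ and $T_2\ge c\sqrt N$.*

We prove these in §4.1 and §4.2, and derive two consequences in §4.3.

### 4.1 Proof of Theorem 4.1

We use three standard consequences of reversibility:
$$D_\infty(2t)=D_2(t)^2,\qquad D_r(s+t)\le D_r(s)D_1(t),\qquad D_2(s+t)\le e^{-\lambda t}D_2(s).\tag{4.1}$$
For the second, the symmetric kernel $k_t-1$ defines an operator of norm at most $D_1(t)$ on $L^1$ and $L^\infty$, hence on every $L^r$. Its $L^2$ norm is $e^{-\lambda t}$, so we also get $\lambda T_1\ge\log4>1$.

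Suppose $D_1(t)\le\varepsilon\le1/2$, so that $\mathsf{TV}(\delta_xP_t,\mathfrak m)\le1/4$ for all $x$. Theorem 1.1 with $(p,q)=(1/2,2)$ and (2.1) give
$$\log\big(1+D_2(4t)^2\big)\le\sup_x\mathcal R_{1/2}(\delta_xP_t\|\mathfrak m)\le2\log\tfrac43.$$
Thus $D_\infty(8t)=D_2(4t)^2\le7/9$. By (4.1), $D_2(5t)\le\varepsilon$ and $D_\infty(9t)\le\varepsilon$.

For the refined bounds, let $t>T_1$, so that the total variation distance at time $t$ is at most $1/8$. Put $s=\sqrt{t/\lambda}$. Theorem 1.1 with $p=t/(t+s)$ and $q=2$, followed by (2.1), gives
$$\log\big(1+D_2(2t+2s)^2\big)\le\Big(1+\frac ts\Big)\log\frac87\le\frac{1+\sqrt{\lambda t}}7.$$
After a further time $s+2/\lambda$, the distance $D_2$ is at most
$$\exp\Big(\frac{1+\sqrt{\lambda t}}{14}-\sqrt{\lambda t}-2\Big)<\frac14.$$
Since $1/\lambda\le s$, we obtain $T_2\le2t+5s$. Let $t\downarrow T_1$, and note that $T_\infty\le2T_2$ by (4.1). Optimality of the constants is shown in Appendix B. ∎

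### 4.2 Proof of Theorem 4.2

**The metric.** Let $G=SO(3)$, with Haar probability measure $m$. Let $X,Y,Z\in\mathfrak{so}(3)$ be the cross products with $e_1,e_2,e_3$, viewed also as left-invariant vector fields. On $G^N$ define
$$L_N^0=\Big(\sum_jZ_j\Big)^2+\sum_jX_j^2,\qquad L_N=L_N^0+\frac1N\sum_j(X_j^2+Y_j^2+Z_j^2).$$
The operator $L_N$ is an elliptic sum of squares of left-invariant fields on a unimodular group. It is therefore the Laplacian of a left-invariant metric. By invariance, we may start the diffusion at the identity.

Let $W,B^1,\dots,B^N$ be independent standard Brownian motions and let $\theta=\sqrt2\,W$. The diffusion generated by $L_N^0$ solves
$$dg^j=g^j\circ(\sqrt2\,X\,dB^j+Z\,d\theta).$$
Conditionally on $\theta$, the rotations $g_t^1,\dots,g_t^N$ are i.i.d., with some law $\nu_t^\theta$.

The last term of $L_N$ is bi-invariant, so it commutes with $L_N^0$. Hence the law $\mu_t$ of the $L_N$-diffusion is that of $(g_t^j\xi^j)_{j\le N}$, where the $\xi^j$ are i.i.d. and independent of everything else. Since $X^2+Y^2+Z^2=-2I$ as matrices, $\mathbb E\xi^j=e^{-2t/N}I$.

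**Upper bound on $T_1$.** We have $[Z_1+Z_2,X_j]=Y_j$ and $[X_j,Y_j]=Z_j$. So $L_2^0$ satisfies Hörmander's condition on the fixed compact connected group $G^2$. It therefore has a smooth heat kernel and a spectral gap, and the density of $(g_t^1,g_t^2)$ is at most $1+Ce^{-ct}$ for $t\ge1$.

Let $\mathcal P$ be a finite partition of $G$ into sets of positive measure. By Cauchy–Schwarz and conditional independence,
$$\mathbb E\Big(\sum_{A\in\mathcal P}|\nu_t^\theta(A)-m(A)|\Big)^2\le\sum_{A\in\mathcal P}\frac{\mathbb P(g_t^1\in A,\ g_t^2\in A)}{m(A)}-1\le Ce^{-ct}.$$
Refining the partitions gives $\mathbb E\,\mathsf{TV}(\nu_t^\theta,m)\le Ce^{-ct/2}$. Total variation is convex, is subadditive over products, and does not increase under convolution. Therefore
$$D_1(t)\le CNe^{-ct/2}\qquad(t\ge1),\tag{4.2}$$
and $T_1\le C\log N$.

**Lower bound on $T_2$.** Fix $t\in[1,N]$ and let $\delta=1/(2\sqrt t)$. Let $S$ be the event that $|\theta_s|\le\delta$ for all $s\le t$. Optional stopping for the martingale $e^{\pi^2s/(4\delta^2)}\cos(\pi\theta_s/(2\delta))$ gives
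$$\mathbb P(S)\ge e^{-\pi^2t/(4\delta^2)}\ge e^{-10t^2}.$$

We show that on $S$ each rotation remains correlated with the identity. Put
$$h_s=g_s^1e^{-\theta_sZ},\qquad v_s=e^{\theta_sZ}e_1=(\cos\theta_s,\sin\theta_s,0).$$
Writing $X_v$ for the cross product with $v$, Itô's formula gives
$$dh=\sqrt2\,hX_v\,dB^1+h(vv^{\mathsf T}-I)\,ds.$$
So $r_s=\mathbb E[h_s^{\mathsf T}e_1\mid\theta]$ solves $\dot r=(vv^{\mathsf T}-I)r$ with $r_0=e_1$. In polar coordinates $r=|r|(\cos\psi,\sin\psi,0)$, this reads
$$\frac d{ds}\log|r|=-\sin^2(\theta-\psi),\qquad\dot\psi=\sin(\theta-\psi)\cos(\theta-\psi).$$

On $S$, the second equation keeps $\psi$ in $[-\delta,\delta]$, because $2\delta\le1<\pi/2$. The first then gives $|r_t|\ge e^{-4\delta^2t}=e^{-1}$. Let $\varphi(g)=\langle e_1,ge_1\rangle$. On $S$ we obtain
$$\mathbb E[\varphi(g_t^j\xi^j)\mid\theta]=e^{-2t/N}\langle r_t,v_t\rangle\ge e^{-3}\cos1=:2c_0.$$

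Let $E\subset G^N$ be the set where the average of $\varphi$ over the $N$ coordinates is at least $c_0$. This average is at most $1$, so $E$ has conditional probability at least $c_0$ on $S$. Thus $\mu_t(E)\ge c_0e^{-10t^2}$.

Under $m$, the function $\varphi$ has mean zero and takes values in $[-1,1]$. Hoeffding's inequality gives $m^{\otimes N}(E)\le e^{-c_0^2N/2}$. By Cauchy–Schwarz,
$$1+D_2(t)^2\ge\frac{\mu_t(E)^2}{m^{\otimes N}(E)}\ge c_0^2\exp\Big(\frac{c_0^2N}2-20t^2\Big)\qquad(1\le t\le N).\tag{4.3}$$
At $t=c_0\sqrt N/10$, the right side tends to infinity with $N$. Since $D_2$ is nonincreasing, $T_2\ge c\sqrt N$. ∎

### 4.3 Lattices and infinite-dimensional groups

Let $\Lambda\subset\mathbb R^n$ be a full-rank lattice with dual $\Lambda^*$, and put
$$\Theta(s)=\sum_{w\in\Lambda^*\setminus\{0\}}e^{-\pi s^2|w|^2}.$$
The smoothing parameter is $\eta_\varepsilon(\Lambda)=\inf\{s:\Theta(s)\le\varepsilon\}$. Let $\gamma_s$ be the Gaussian with density proportional to $e^{-\pi|x|^2/s^2}$, reduced modulo $\Lambda$.

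**Corollary 4.3** (smoothing parameter). *If $\mathsf{TV}(\gamma_s,\mathfrak m)\le\varepsilon/2$ with $\varepsilon\le1/2$, then $\eta_\varepsilon(\Lambda)\le3s$. Moreover, for all $s>0$,*
$$\log\big(1+\Theta(2s)\big)\le\mathsf{KL}(\gamma_s\|\mathfrak m)\le\log\big(1+\Theta(\sqrt2\,s)\big).$$

*Proof.* With $s^2=4\pi t$ we have $\gamma_s=\delta_0P_t$, and Poisson summation gives $D_\infty(t)=\Theta(s)$. The first claim now follows from Theorem 4.1. By (4.1), the second claim is
$$\mathcal R_2(\delta_0P_{2t}\|\mathfrak m)\le\mathcal R_1(\delta_0P_t\|\mathfrak m)\le\mathcal R_2(\delta_0P_t\|\mathfrak m).$$
These inequalities are Theorem 1.1 and monotonicity in the order. ∎

Next, let $\Gamma$ be a compact connected metrizable group, written as an inverse limit of Lie groups $\Gamma_j$. Call a convolution semigroup $(\mu_t)$ on $\Gamma$ *Brownian* if its image on each $\Gamma_j$ is the heat semigroup of a left-invariant metric. Call it *central* if these metrics are bi-invariant.

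For product semigroups on the infinite torus, the relation between absolute continuity and continuity of the density is classical [Ber76]. The next result needs no product structure.

**Corollary 4.4** (infinite-dimensional groups).

1. *Let $(\mu_t)$ be central, and let $t_*$ be the infimum of the times at which $\mu_t$ is not singular with respect to Haar measure. For $q>1$ and $t>qt_*$, the measure $\mu_t$ has a density in $L^q$. In particular, it is absolutely continuous for $t>t_*$ and has a continuous density for $t>4t_*$.*
2. *There is a non-central Brownian semigroup that is absolutely continuous for every $t>0$ but never has a density in $L^2$.*

*Proof.* (1) Choose $s<t/q$ such that $\mu_s$ is not singular. Its total variation distance $\delta$ from Haar measure is then less than $1$. Apply Theorem 1.1 on $\Gamma_j$ with $p=qs/t<1$, followed by (2.1). This bounds the order-$q$ divergence of the image of $\mu_t$ by $(1-p)^{-1}\log\frac1{1-\delta}$, uniformly in $j$.

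The densities of these images thus form an $L^q$-bounded martingale, whose limit is the density of $\mu_t$. For $t>4t_*$, the measure $\mu_t=\mu_{t/2}*\mu_{t/2}$ is a convolution of two $L^2$ densities, so its density is continuous.

(2) On $\prod_{N\ge2}G^N$, run independent diffusions with generators $N^{1/4}L_N$. Fix $t>0$. Each factor has a positive density, and by (4.2) the total variation distances of the factors from Haar measure are summable. Kakutani's theorem gives absolute continuity. By (4.3) at time $N^{1/4}t$, the $L^2$ norms of the marginal densities are unbounded. ∎

## 5 Rényi mixing from a typical point

In this section $M=\mathbb R^n$, and $V$ is smooth and convex with bounded Hessian $H=\nabla^2V$. No estimate depends on the size of $H$.

**Theorem 5.1.** *For all $q\ge1$ and $t\ge q/\lambda$,*
$$\int\mathcal R_q(\delta_xP_t\|\mathfrak m)\,\mathfrak m(dx)\le\frac{e\,n}2\,e^{-\lambda t/q}.$$

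For $q=1$, the left side is the mutual information between the endpoints of a stationary trajectory. For $\delta,\varepsilon\in(0,1]$, Markov's inequality gives $\mathcal R_q\le\varepsilon$ at time $q\lambda^{-1}\log\frac{3n}{\delta\varepsilon}$, for all $x$ outside a set of measure $\delta$. For isotropic $\mathfrak m$, the recent proofs of the Kannan–Lovász–Simonovits conjecture give $\lambda\ge c$ [BKL26, BK26]. The standard Gaussian shows that the factor $\log n$ is necessary.

As in [AC24], we first contract a synchronous coupling and then regularize. Without strong convexity, the contraction holds only on average. Let $X_t^x$ solve $dX=-\nabla V(X)\,dt+\sqrt2\,dB$ from $x$. Its Jacobian $J_t=\nabla_xX_t^x$ satisfies $\dot J=-H(X)J$, so $\|J_t\|_{\rm op}\le1$.

**Lemma 5.2** (average contraction). $\displaystyle\int\mathbb E\|J_t\|_{\rm HS}^2\,d\mathfrak m\le ne^{-\lambda t}$.

The proof uses the Helffer–Sjöstrand operator [HS94]. Its first step is a weighted analogue of an eigenvalue comparison for differential forms on convex domains [GS04].

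*Proof.* **Vector fields.** On $L^2(\mathfrak m;\mathbb R^n)$, let $\mathcal A=-L+H$. This is a bounded symmetric perturbation of $-L$, so it is self-adjoint. The Feynman–Kac formula gives
$$e^{-t\mathcal A}u(x)=\mathbb E[J_t^{\mathsf T}u(X_t^x)].$$
We claim that $\mathcal A\succeq\lambda$.

Let $\mathcal G$ be the closure of the set of gradients of Lipschitz $C^1$ functions. The chain rule gives $e^{-t\mathcal A}\nabla f=\nabla P_tf$. So the semigroup preserves $\mathcal G$, and by self-adjointness it preserves $\mathcal G^\perp$. It suffices to treat the two subspaces separately.

- On $\mathcal G$, the spectral theorem for $L$ gives $\|\nabla P_tf\|_2\le e^{-\lambda t}\|\nabla f\|_2$.
- Constant fields are gradients, so every $u\in\mathcal G^\perp$ has mean zero. For such $u$ in the domain of $\mathcal A$, convexity and the Poincaré inequality give $\langle u,\mathcal Au\rangle\ge\int\|\nabla u\|_{\rm HS}^2\,d\mathfrak m\ge\lambda\|u\|_2^2$.

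This proves the claim.

**Matrix fields.** On $L^2(\mathfrak m;\mathbb R^{n\times n})$, define the self-adjoint operator $\mathcal BU=-LU+HU+UH$. The first two terms apply $\mathcal A$ to each column of $U$. The last term is nonnegative, since $\mathrm{tr}(UHU^{\mathsf T})\ge0$. Hence $\mathcal B\succeq\lambda$.

The Feynman–Kac formula now reads $e^{-t\mathcal B}U(x)=\mathbb E[J_t^{\mathsf T}U(X_t^x)J_t]$. Taking $U\equiv I$ gives
$$\int\mathbb E\|J_t\|_{\rm HS}^2\,d\mathfrak m=\langle I,e^{-t\mathcal B}I\rangle\le ne^{-\lambda t}.\qquad∎$$

*Proof of Theorem 5.1.* Fix the Brownian path and apply the Poincaré inequality to each coordinate of $x\mapsto X_s^x$. Averaging over the path and using Lemma 5.2,
$$\iint\mathbb E|X_s^x-X_s^y|^2\,\mathfrak m(dx)\,\mathfrak m(dy)\le\frac{2n}\lambda e^{-\lambda s}.$$
If $y\sim\mathfrak m$, then $X_s^y\sim\mathfrak m$. Joint convexity of $\mathsf{KL}$, together with Lemma 2.1(2) at time $1/\lambda$, therefore gives
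$$\int\mathsf{KL}(\delta_xP_{s+1/\lambda}\|\mathfrak m)\,\mathfrak m(dx)\le\frac\lambda4\cdot\frac{2n}\lambda e^{-\lambda s}=\frac n2e^{-\lambda s}.$$
This is the case $q=1$. For $q>1$, Theorem 1.1 with $p=1$ gives $\mathcal R_q(\delta_xP_t\|\mathfrak m)\le\mathsf{KL}(\delta_xP_{t/q}\|\mathfrak m)$. ∎

**Remark 5.3.** Nonnegative curvature alone does not imply Theorem 5.1. By the Minkowski–Hlawka theorem, there is a flat torus of volume one with $\lambda\ge cn$. On any flat torus of volume one, $\mathsf{KL}(\delta_xP_t\|\mathfrak m)\ge-\frac n2\log(4\pi et)$. So mixing there takes at least $cn$ relaxation times.

## 6 Discussion

- **What is the best constant for flat tori?** Theorem 4.1 gives $T_\infty\le(4+o(1))T_1$ when $\lambda T_1\to\infty$. Our extremal example is a weighted interval, and the constant for lattices may be smaller.
- **How large can the ratio be for left-invariant metrics?** Theorem 4.2 gives order $\sqrt n/\log n$. We have no matching upper bound.
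- **What is the sharp rate from a typical point?** For $q=1$, Theorem 5.1 gives the rate $e^{-\lambda t}$, while Gaussians have the rate $e^{-2\lambda t}$. We do not know whether the factor $2$ can be recovered in general.

## Appendix A. Deferred details for §3

*Proof of Lemma 3.4.* Put $u_s=Q_sg$, $r=r(s)=b+s/\sigma^2$ and $\Phi(s)=\log\|e^{u_s}\|_{L^r(\mu)}$. Since $g$ is bounded, $u$ is bounded, and it is Lipschitz on $[s_0,s_1]\times M$ whenever $0<s_0<s_1$.

The inequality $\frac{d(x,z)^2}{s+h}\le\frac{d(x,y)^2}h+\frac{d(y,z)^2}s$ gives
$$u_{s+h}(x)\le u_s(y)+\frac{d(x,y)^2}{2h}.$$
At an interior point of differentiability, take $y=\exp_x(-h\nabla u_s(x))$ and let $h\downarrow0$. This shows that $\partial_su\le-|\nabla u|^2/2$ almost everywhere.

Since $\mu$ is absolutely continuous, for almost every $s$ with $r\neq0$ we have
$$\Phi'(s)\int e^{ru}d\mu=\frac{\mathrm{Ent}_\mu(e^{ru})}{\sigma^2r^2}+\int(\partial_su)\,e^{ru}d\mu\le0.$$
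The last step uses $\mathrm{LSI}(\sigma^2)$ for $e^{ru/2}$.

The function $\Phi$ is locally Lipschitz where $r\ne0$ and continuous where $r=0$. It is therefore nonincreasing. Finally, $u_s\le g$ gives $\lim_{s\downarrow0}\Phi(s)\le\log\|e^g\|_{L^b(\mu)}$. ∎

## Appendix B. Deferred details for §4

*Optimality in Theorem 4.1.* Take $M=[0,\ell]$ and $V(x)=x$, and let $\ell\to\infty$.

Synchronously coupled reflected paths stay ordered. They have all merged once the path started at $\ell$ reaches $0$. Until then, that path is at most $\ell-t+\sqrt2B_t$. Hence $D_1(t)\le2\,\mathbb P(\sqrt2B_t>t-\ell)$, and $T_1\le(1+o(1))\ell$.

With $\omega=\pi/\ell$, the first nonconstant Neumann eigenfunction is
$$\phi(x)=e^{x/2}\Big(\cos\omega x-\frac{\sin\omega x}{2\omega}\Big),\qquad\lambda=\frac14+\omega^2.$$
It satisfies $\phi(\ell)^2=e^\ell$ and $\|\phi\|_{L^2(\mathfrak m)}^2\le C\ell^3$. The spectral expansion of the kernel gives
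$$D_2(t/2)^2=D_\infty(t)\ge k_t(\ell,\ell)-1\ge c\,\ell^{-3}e^{\ell-\lambda t}.$$
Therefore $T_2\ge(2-o(1))\ell$ and $T_\infty\ge(4-o(1))\ell$, while $\sqrt{T_1/\lambda}=o(\ell)$. ∎

## References

- [AC23] J. M. Altschuler and S. Chewi. Shifted composition I: Harnack and reverse transport inequalities. arXiv:2311.14520.
- [AC24] J. M. Altschuler and S. Chewi. Faster high-accuracy log-concave sampling via algorithmic warm starts. *J. ACM* 71(3), 2024.
- [Ber76] C. Berg. Potential theory on the infinite dimensional torus. *Invent. Math.* 32, 1976.
- [BGL01] S. Bobkov, I. Gentil and M. Ledoux. Hypercontractivity of Hamilton–Jacobi equations. *J. Math. Pures Appl.* 80, 2001.
- [BGL14] D. Bakry, I. Gentil and M. Ledoux. *Analysis and Geometry of Markov Diffusion Operators*. Springer, 2014.
- [BK26] K. Balasubramanian and S. Kasiviswanathan. A dimension-free bound on the Poincaré constant of isotropic log-concave measures. arXiv:2610.07728.
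- [BKL26] P. Bizeul, B. Klartag and J. Lehec. Presenting a proof of the Kannan–Lovász–Simonovits conjecture. arXiv:2610.05474.
- [Bor82] C. Borell. Positivity improving operators and hypercontractivity. *Math. Z.* 180, 1982.
- [BS01] A. Bendikov and L. Saloff-Coste. Central Gaussian semigroups of measures with continuous density. *J. Funct. Anal.* 186, 2001.
- [CS08] G.-Y. Chen and L. Saloff-Coste. The cutoff phenomenon for ergodic Markov processes. *Electron. J. Probab.* 13, 2008.
- [DR16] D. Dadush and O. Regev. Towards strong reverse Minkowski-type inequalities for lattices. *FOCS*, 2016.
- [FMTT18] V. Feldman, I. Mironov, K. Talwar and A. Thakurta. Privacy amplification by iteration. *FOCS*, 2018.
- [GS04] P. Guerini and A. Savo. Eigenvalue and gap estimates for the Laplacian acting on $p$-forms. *Trans. Amer. Math. Soc.* 356, 2004.
- [HS94] B. Helffer and J. Sjöstrand. On the correlation for Kac-like models in the convex case. *J. Stat. Phys.* 74, 1994.
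- [KV25] Y. Kook and S. Vempala. Zeroth-order logconcave sampling. arXiv:2507.18021.
- [LMW24] J. Liang, S. Mitra and A. Wibisono. On independent samples along the Langevin diffusion and the unadjusted Langevin algorithm. arXiv:2402.17067v1.
- [LV24] Y. T. Lee and S. Vempala. Eldan's stochastic localization and the KLS conjecture: isoperimetry, concentration and mixing. *Ann. of Math.* 199, 2024.
- [Mau91] B. Maurey. Some deviation inequalities. *Geom. Funct. Anal.* 1, 1991.
- [MR07] D. Micciancio and O. Regev. Worst-case to average-case reductions based on Gaussian measures. *SIAM J. Comput.* 37, 2007.
- [Ped26] F. Pedrotti. Entropy-Wasserstein regularization, defective local concentration and a cutoff criterion beyond non-negative curvature. arXiv:2601.13259.
- [PR04] Y. Peres and D. Revelle. Mixing times for random walks on finite lamplighter groups. *Electron. J. Probab.* 9, 2004.
- [PS25] F. Pedrotti and J. Salez. A transport approach to the cutoff phenomenon. Preprint, 2025.
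- [RS24] O. Regev and N. Stephens-Davidowitz. A reverse Minkowski theorem. *Ann. of Math.* 199, 2024.
- [Sal25] J. Salez. Cutoff for non-negatively curved diffusion processes. arXiv:2501.01304.
- [SC94] L. Saloff-Coste. Precise estimates on the rate at which certain diffusions tend to equilibrium. *Math. Z.* 217, 1994.
- [SC04] L. Saloff-Coste. On the convergence to equilibrium of Brownian motion on compact simple Lie groups. *J. Geom. Anal.* 14, 2004.
- [SC10] L. Saloff-Coste. Analysis on compact Lie groups of large dimension and on connected compact groups. *Colloq. Math.* 118, 2010.
- [Wan97] F.-Y. Wang. Logarithmic Sobolev inequalities on noncompact Riemannian manifolds. *Probab. Theory Related Fields* 109, 1997.
- [Wan14] F.-Y. Wang. *Analysis for Diffusion Processes on Riemannian Manifolds*. World Scientific, 2014.
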